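\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\sr}{\mathsf r}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\spt}{supp}

\title[Schoen--Yau--Schick descent to fibres of dimension at most eleven]{Schoen--Yau--Schick Descent to Fibres of Dimension at Most Eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

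\begin{document}

\begin{abstract}
Let $M^n$ be a closed oriented manifold of positive scalar curvature. We prove that capping $[M]$ with $n-d$ integral one-classes gives a class represented by a smooth manifold of positive scalar curvature, for $2\le d\le 11$ and every $n$. The case $d=2$ is the Schoen--Yau--Schick obstruction, proved in all dimensions by Jia. The conclusion persists after connected sum with an arbitrary, possibly noncompact, manifold. It yields Rosenberg's stability conjecture with any number of circle factors for oriented manifolds of dimensions $5$ to $10$, and for spin or oriented totally non-spin manifolds of dimension $11$. The proof replaces each $\mu$-bubble of the descent by a nearby hypersurface with smaller singular set, and removes the last singularities by doubling.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}
A closed two-sided stable minimal hypersurface in a manifold of positive scalar curvature (PSC) again admits a PSC metric. This observation of Schoen--Yau \cite{SY79} has a homological form. Let $H_d^+(M)\subset H_d(M;\Z)$ be the subgroup of classes represented by maps from closed oriented PSC $d$-manifolds. Schick \cite{Sch98} showed that cap product with an integral one-class sends $H_n^+$ to $H_{n-1}^+$ for $3\le n\le7$. The generic regularity theorems of Smale \cite{Sma93}, Chodosh--Mantoulidis--Schulze \cite{CMS23} and Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW25} extend this to $n\le 11$.

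For $n\ge12$ it is not known whether singularities can be perturbed away, and one has to descend through them. Schoen--Yau \cite{SY17} proposed minimal slicings for this purpose. Conformal blow-up of the singular set was combined with generic regularity by Bi--Hao--He--Shi--Zhu \cite{BHHSZ26}, and was carried out in all dimensions by Brendle--Wang \cite{BW26} and Bi--Zhu \cite{BZ26}. Using the method of Bi--Zhu, Jia \cite{Jia26} proved that capping the fundamental class of a closed PSC manifold $M^n$ with $n-2$ one-classes always gives a spherical class, that is, an element of $H_2^+(M)$. Equivalently, closed Schoen--Yau--Schick (SYS) manifolds admit no PSC metric. In these descents the $m$-dimensional slice has a singular set of dimension at most $m-7$, so smoothness is guaranteed only for $m\le6$.

We show that the descent produces a smooth PSC representative in every dimension up to eleven, whatever the dimension of $M$.

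\begin{theorem}\label{thm:main}
Let $M^n$ be closed, connected and oriented, let $\alpha_1,\dots,\alpha_k\in H^1(M;\Z)$ with $k\ge1$, and suppose that $d=n-k$ satisfies $2\le d\le11$. Assume that $M\#Z$ has a complete PSC metric for some connected $n$-manifold $Z$ without boundary, for instance $Z=S^n$. Then
$$
[M]\frown(\alpha_1\smile\cdots\smile\alpha_k)\in H_d^+(M).
$$
\end{theorem}

The case $d=2$, $Z=S^n$ is \cite[Theorem 1.1]{Jia26}. The case $d=2$ with arbitrary $Z$ was proved for $n\le7$ by Chen \cite{Che24}, after Chodosh--Li \cite{CL24}. The case $k=1$, $d=11$ is Schick's theorem in dimension twelve, where generic regularity is open. Already $d=3$ obstructs manifolds which are not SYS, are rationally inessential and have no spin cover; see Proposition~\ref{prop:example}.

The descent retains the bordism class of the fibre, and not only its homology class.

\begin{theorem}\label{thm:fibre}
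Let $(X^n,g_X)$ be connected, complete and oriented, without boundary, with $R_{g_X}>0$. Let $\Phi:X\to\R^{k}$, $k\ge1$, be a smooth map with regular value $0$ such that
\begin{equation}\label{eq:Phi}
\sup_X\frac{|d\Phi|}{R_{g_X}}<\infty,\qquad
\liminf_{x\to\infty}|\Phi|>0,\qquad
\lim_{x\to\infty}\frac{|d\Phi|}{|\Phi|^2}=0.
\end{equation}
Let $Y=\Phi^{-1}(0)$, a closed normally framed submanifold of dimension $d=n-k$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $2\le d\le10$, then $Y$ is framed cobordant in $X$ to a closed submanifold admitting a PSC metric.
\item If $2\le d\le11$, then $[Y]\in\Omega_d(X)$ is represented by a PSC manifold. Here $\Omega$ is oriented bordism, and may be taken to be spin bordism when $X$ is spin.
\end{enumerate}
\end{theorem}

PSC representatives may be empty or disconnected. Condition \eqref{eq:Phi} holds if $\inf R_{g_X}>0$ and $\Phi$ is proper and Lipschitz, so Theorem~\ref{thm:fibre} extends \cite[Theorem 1.2]{Jia26}. It has the following consequence, proved in Appendix~\ref{app:stability}.

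\begin{theorem}\label{thm:stability}
Let $Y^d$ be closed, connected and oriented, with $2\le d\le11$ and $d\ne4$. If $d=11$, assume that $Y$ is spin or that its universal cover is not spin. Then, for every $k\ge1$, $Y\times\T^k$ admits a PSC metric if and only if $Y$ does. The same holds with any closed manifold of nonpositive sectional curvature in place of $\T^k$.
\end{theorem}

For $k=1$ this is Rosenberg's $S^1$-stability conjecture \cite[Conjecture 1.24]{Ros07}, which is false for $d=4$. Smooth minimal hypersurfaces give the torus statement when $d+k\le11$; compare \cite{Rad23}. A recent preprint of Xu \cite{Xu26} asserts torus stability under the hypothesis $\chi(Y)=0$, and LeBrun \cite{LeB26} has shown that this hypothesis does not suffice in dimension four. Our arguments are independent of that preprint. We do not prove any of the three theorems for $d\ge12$.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:fibre}]
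If $Z$ is not orientable, the orientation cover of $M\#Z$ has the form $M\#Z'$ with $Z'$ oriented. So assume that $Z$ is oriented. Represent $(\alpha_1,\dots,\alpha_k)$ by a smooth map $\Theta:M\to\T^k$ which has $0$ as a regular value and equals a constant $\theta\ne0$ near the ball used for the connected sum. Extend it by $\theta$ over $M\#Z$. Pulling back $\R^k\to\T^k$ gives a covering $\widehat X\to M\#Z$ and a lift $\Phi:\widehat X\to\R^k$.

Over the compact part coming from $M$, the map $\Phi$ is proper, $|d\Phi|$ is bounded, and the scalar curvature has a positive lower bound. Elsewhere $\Phi$ is locally constant, with values in a coset of $\Z^k$ not containing $0$. Hence \eqref{eq:Phi} holds on each component of $\widehat X$. The compact fibre $\Phi^{-1}(0)$ projects diffeomorphically onto $\Theta^{-1}(0)$, which represents the cap product up to sign. Apply Theorem~\ref{thm:fibre}(ii) to the components meeting this fibre, and push forward by $\widehat X\to M\#Z\to M$.
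\end{proof}

The proof of Theorem~\ref{thm:fibre} is a descent by Gromov's $\mu$-bubbles \cite{Gro23}. The weighted scalar curvature and the cylindrical blow-up are those of \cite{BW26,BZ26,Jia26}. We add three steps.

First, the theorem of \cite{CMSW25} concerns area minimizers and does not apply to $\mu$-bubbles. We show that a bubble minimizes area exactly for a suitable Lipschitz weight. Smoothing the weight gives nearby minimizers with generic singular sets. The Hessians of the smoothed weights are unbounded, so the second variation gives no uniform information about these minimizers. We recover the scalar curvature inequality from an estimate which uses only almost minimality and a bound on the mean curvature.

Second, when $d\le10$ a generic fibre misses the new singular set. We then discard a neighborhood of that set, so that each stage of the descent is again smooth and compact.

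Third, when $d=11$ the fibre meets the singular set in a totally disconnected set. We cut the terminal slice near these points, double it, and send the second half of the double to a point outside a collar. This changes the bordism class only by an element of $\Omega_{11}(\mathrm{pt})$.

\section{Preliminaries}\label{sec:prelim}
In this section $(N^m,g)$ is closed and oriented, and $p=m-1\ge2$. A Caccioppoli set $E\subset N$ is represented by an open set whose boundary $\Sigma=\partial E$ is the support of its perimeter measure; this is possible for all the minimizers below. We write $\Sigma=\Sigma_\reg\sqcup S$ for the regular and singular parts, $\nu$ for the outward normal, $A$ for the second fundamental form, and $H=\operatorname{div}_\Sigma\nu$. Integrals are taken with respect to Riemannian measures.

\subsection{Almost minimizing boundaries}
\begin{definition}[$\Lambda$-boundaries and bubbles]
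We call $\Sigma=\partial E$ a \emph{$\Lambda$-boundary} if
$$
\Per(E;B_r)\le\Per(F;B_r)+\Lambda r^m\quad\text{whenever }E\Delta F\Subset B_r,\ r\le\Lambda^{-1},
$$
and $\Sigma_\reg$ is smooth with $|H|\le\Lambda$. For $f,h\in C^\infty(N)$, an \emph{$h$-bubble} is a minimizer, among all Caccioppoli sets in $N$, of
$$
\mathcal F(E)=\int_{\partial^*E}e^{-f}-\int_Ehe^{-f}.
$$
\end{definition}

Bubbles exist by $BV$ compactness. They satisfy $H=df(\nu)+h$, and their boundaries are $\Lambda$-boundaries for some $\Lambda$. Let $g_j\to g$ smoothly, and let $\Sigma_j=\partial E_j$ be $\Lambda$-boundaries for $g_j$, with $\Lambda$ fixed. We use the following standard facts; see \cite{Tam82} and \cite[Appendix A]{Eic09}.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} Area and volume density estimates hold uniformly in $j$, and $\dim_\HH S_j\le p-7$.
\item\label{R2} If $E_j\to E$ in $L^1$, then $\Sigma_j\to\Sigma$ in Hausdorff distance and as measures. Near compact subsets of $\Sigma_\reg$ the $\Sigma_j$ are single graphs converging in $C^1$. Since $|H|\le\Lambda$, these graphs are bounded in $W^{2,q}$ for every $q<\infty$.
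\item\label{R3} Rescalings about points of $\Sigma_j$ at scales tending to zero subconverge, in the same sense, to an area-minimizing boundary in $\R^m$. The rescaled mean curvatures tend to zero, so the graphs converge strongly in $W^{2,q}$. The regular part of the limit is analytic, stable and connected \cite{BG72}.
\item\label{R4} There are $s>2$ and $C$, independent of $j$, with $\|\psi\|_{L^s}\le C\|\psi\|_{H^1}$ for $\psi\in C_c^\infty(\Sigma_{j,\reg})$ \cite{HS74}.
\end{enumerate}
We also use two deeper results.

\begin{theorem}[{\cite[Theorem 1.2]{CMSW25}}]\label{thm:CMSW}
For every nonzero class in $H_p(N;\Z)$ there are arbitrarily $C^\infty$-small perturbations of $g$ for which every minimizing current in that class is smooth if $p\le10$, and has singular set of Hausdorff dimension less than $p-10$ if $p\ge11$.
\end{theorem}

\begin{theorem}[\cite{NV20}]\label{thm:NV}
If $\Sigma$ is a locally area-minimizing boundary for a smooth metric on $N$, there is $C$ such that every $r$-separated subset of $S\cap B_R(x)$ has at most $C(R/r)^{p-7}$ points, for all $x$ and $0<r\le R$.
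\end{theorem}

\subsection{A uniform curvature estimate}
The next estimate replaces the stability inequality. For area minimizers, Hardy inequalities of this kind appear in work of Lohkamp \cite{Loh15}.

\begin{proposition}\label{prop:curv}
There is $C$, independent of $j$, such that every $\psi\in C_c^\infty(\Sigma_{j,\reg})$ satisfies
$$
\int|A|^2\psi^2\le2\int|d\psi|^2+C\int\psi^2,\qquad
\int\frac{\psi^2}{\dist(\cdot,S_j)^2}\le C\int\bigl(|d\psi|^2+\psi^2\bigr).
$$
\end{proposition}
\begin{proof}
Embed $N$ in a Euclidean space, so that normals at different points can be compared. For $x\in\Sigma_{j,\reg}$, let $\sr(x)$ be the supremum of the radii $r\le\varepsilon_0$ such that $B_r(x)$ misses $S_j$ and $\nu$ oscillates by at most $\varepsilon_0$ on $\Sigma_j\cap B_r(x)$. Then $\sr$ is positive and $1$-Lipschitz, and $\sr\le\dist(\cdot,S_j)$. For small fixed $\varepsilon_0$, the set $\Sigma_j\cap B_{\sr(x)/2}(x)$ is a single graph of small slope, with scale-invariant interior $W^{2,q}$ bounds. Let $D_x$ be its part over the disc of radius $\sr(x)/4$.

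\emph{Step 1.} We claim that, uniformly in $j$ and $x$,
$$
\sr(x)^{-2}\int_{D_x}\psi^2\le C\int_{D_x}\bigl(|d\psi|^2+|A|^2\psi^2+\psi^2\bigr).
$$
Along a sequence of counterexamples $\sr(x)\to0$. Rescale so that $\sr(x)=1$ and $\int_{D_x}\psi^2=1$. The functions subconverge to a nonzero constant, so the limit in \ref{R3} has $A=0$ on an open set. By analyticity and connectedness it is a hyperplane. The convergence is then $C^1$ on $B_2$, which contradicts $\sr(x)=1$.

Since $\sr$ is Lipschitz, the discs $D_x$ contain a cover with bounded overlap. Summing gives
\begin{equation}\label{eq:hardy}
\int\sr^{-2}\psi^2\le C\int\bigl(|d\psi|^2+|A|^2\psi^2+\psi^2\bigr).
\end{equation}

\emph{Step 2.} For every $T>1$ there is $C_T$ such that
\begin{equation}\label{eq:local}
\int|A|^2\psi^2\le\frac32\int|d\psi|^2+C_T\int\psi^2
\end{equation}
whenever $\spt\psi\subset\{\sr\ge r\}\cap B_{Tr}(x)$ for some $x$ and $r$. Indeed, for small $r$ this holds without the last term. Otherwise take counterexamples with $r\to0$, rescale by $r$, and normalize $\int|A|^2\psi^2=1$. The supports converge into a compact subset of the regular part of the limit. By \ref{R3} and Rellich's theorem we obtain a compactly supported function there with $\int|A|^2\psi^2=1$ and $\int|d\psi|^2\le\frac23$, contrary to stability. For $r$ bounded below, $A$ is bounded in every $L^q$ on $\{\sr\ge r\}$, and \eqref{eq:local} follows from \ref{R4} and interpolation.

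\emph{Step 3.} Choose $\xi\in C_c^\infty(-1,1)$ with $\sum_{l\in\Z}\xi(t-l)^2=1$. The function $\xi(T^{-1}\log\sr-l)$ is supported where $r_l\le\sr\le e^{2T}r_l$, with $r_l=e^{T(l-1)}$. Multiply it by ambient cutoffs whose squares sum to one and which are supported in balls of radius $Te^{2T}r_l$. We obtain a locally finite family $\{\chi_i\}$ with
$$
\sum\chi_i^2=1,\qquad\sum|d\chi_i|^2\le CT^{-2}\sr^{-2}.
$$
Apply Step 2, with $Te^{2T}$ in place of $T$, to each $\chi_i\psi$ and sum:
$$
\int|A|^2\psi^2\le\frac32\int|d\psi|^2+\frac C{T^2}\int\sr^{-2}\psi^2+C_T'\int\psi^2.
$$
For large $T$, this and \eqref{eq:hardy} give both assertions.
\end{proof}

For a continuous function $W$ on $\Sigma_\reg$, define
$$
Q_W(\psi)=\int_\Sigma\bigl(c_p|d\psi|^2+W\psi^2\bigr),\qquad c_p=\frac{4(p+1)}p,
$$
and let $\lambda(\Sigma,W)$ be the infimum of $Q_W$ over $\psi\in C_c^\infty(\Sigma_\reg)$ with $\|\psi\|_{L^2}=1$.

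\begin{lemma}[Persistence of positivity]\label{lem:persist}
In the situation of \ref{R2}, suppose that $\Sigma$ is also a $\Lambda$-boundary.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $R_{\Sigma_j}\rightharpoonup R_\Sigma$ weakly in $L^2_{\mathrm{loc}}(\Sigma_\reg)$.
\item Suppose that $W_j\rightharpoonup W$ weakly in $L^2_{\mathrm{loc}}(\Sigma_\reg)$, that $|W|\le C(1+|A|^2)$, and that
\begin{equation}\label{eq:formbound}
-\int_{\Sigma_j}W_j\psi^2\le3\int_{\Sigma_j}|d\psi|^2+C\int_{\Sigma_j}\psi^2,\qquad\psi\in C_c^\infty(\Sigma_{j,\reg}).
\end{equation}
Then $\liminf\lambda(\Sigma_j,W_j)\ge\lambda(\Sigma,W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The Gauss equation gives $R_{\Sigma_j}=R_{g_j}-2\mathrm{Ric}_{g_j}(\nu,\nu)+H^2-|A|^2$. For a local graph function $u_j$, the expression $H^2-|A|^2$ is an affine combination of the entries and the $2\times2$ minors of $D^2u_j$, with uniformly convergent coefficients. These minors are weakly continuous along sequences bounded in $W^{2,4}$.

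(ii) Take normalized $\psi_j$ for which $Q_{W_j}(\psi_j)$ is bounded above. Since $c_p>4$, \eqref{eq:formbound} bounds $\psi_j$ in $H^1$. A subsequence converges on $\Sigma_\reg$, weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$, to some $\psi\in H^1(\Sigma_\reg)$. By \ref{R4} and the convergence of area, no $L^2$ mass concentrates at $S$. Thus $\|\psi\|_{L^2}=1$.

Transplant $\phi\in C_c^\infty(\Sigma_\reg)$ to the graphs $\Sigma_j$ and write
$$
Q_{W_j}(\psi_j)=Q_{W_j}(\psi_j-\phi)+2Q_{W_j}(\psi_j,\phi)-Q_{W_j}(\phi).
$$
Estimating the first term by \eqref{eq:formbound}, we find
$$
\liminf Q_{W_j}(\psi_j)\ge-C\|\psi-\phi\|_{L^2}^2+2Q_W(\psi,\phi)-Q_W(\phi).
$$
The set $S$ has zero capacity by \ref{R1}, so we may let $\phi\to\psi$ in $H^1$. Proposition~\ref{prop:curv}, applied to $\Sigma$, shows that $Q_W$ is continuous on $H^1$. The right side therefore tends to $Q_W(\psi)\ge\lambda(\Sigma,W)$.
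\end{proof}

\subsection{Approximation of bubbles}
\begin{proposition}[Generic approximation]\label{prop:approx}
Let $E$ be a bubble. There are $\Lambda$, smooth metrics $g_j\ge g$ converging smoothly to $g$, and sets $E_j\to E$ in $L^1$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\partial E_j$ is a $\Lambda$-boundary for $g_j$.
\item $E_j$ minimizes perimeter in all balls of a fixed radius, for a smooth metric uniformly equivalent to $g$.
\item $S_j=\varnothing$ if $p\le10$, and $\dim_\HH S_j<p-10$ otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $N$ is connected and $\Sigma\ne\varnothing$. Replacing $g$ by $e^{-2f/p}g$, we may also assume that $f=0$. Then
\begin{equation}\label{eq:almost}
\Per(E)\le\Per(F)+C|E\Delta F|\quad\text{for all }F\subset N.
\end{equation}
Write $\delta=\dist(\cdot,\Sigma)$.

\emph{Step 1: a weighted Poincar\'e inequality.} There are $\delta_0,C>0$ with the following property (compare \cite{DS98}). Every $x$ with $0<\delta(x)\le\delta_0$ is joined to a point $y$ with $\delta(y)=2\delta(x)$ by a path of length at most $C\delta(x)$, on which $\delta\ge\delta(x)/C$.

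If not, rescale a sequence of counterexamples by $\delta(x)\to0$ and use \ref{R3}. The limit has connected regular part and its singular set cannot separate, so its complement has exactly two components. Each contains arbitrarily large balls, as one sees from a tangent cone at infinity. Hence the limit of $x$ is joined in the complement to a point at distance greater than $2$ from the limit boundary. By Hausdorff convergence this path transfers to the sequence, a contradiction.

In particular, every component of $N\setminus\Sigma$ meets $\{\delta\ge\delta_0\}$, so there are finitely many components. Attach handles $S^{p}\times[0,1]$ away from $\Sigma$ to obtain a closed oriented manifold $\widetilde N$ in which $\widetilde N\setminus\Sigma$ is connected. Extend $g$ over the handles, let $\delta$ now be the distance to $\Sigma$ in $\widetilde N$, and decrease $\delta_0$ if necessary. We claim that
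\begin{equation}\label{eq:poincare}
\inf_{c\in\R}\int_{\widetilde N}|u-c|\le C\int_{\widetilde N}\delta\,|Du|,\qquad u\in BV(\widetilde N).
\end{equation}
This is the usual chain argument; compare \cite{BS88}. Let $c$ be the mean of $u$ on a smooth connected domain which is compactly contained in $\widetilde N\setminus\Sigma$ and contains $\{\delta\ge\delta_0/2\}$. Iterating the paths above joins each $x\notin\Sigma$ to this domain by a chain of overlapping balls $B_{\delta(y)/4}(y)$. These satisfy $\dist(x,y)\le C\delta(y)$, and there are boundedly many of each dyadic size. The ordinary Poincar\'e inequalities along the chain bound the mean of $|u-c|$ on $B_{\delta(x)/4}(x)$ by
$$
C\int_{\{y:\ \dist(x,y)\le C\delta(y)\}}\delta(y)^{1-m}\,|Du|(y).
$$
Integration in $x$ proves \eqref{eq:poincare}.

\emph{Step 2: $\Sigma$ minimizes a weighted area.} Every integral cycle in $\widetilde N$ homologous to $\llbracket\Sigma\rrbracket$ has the form $T=\llbracket\Sigma\rrbracket+\partial(u\llbracket\widetilde N\rrbracket)$ with $u\in BV(\widetilde N;\Z)$. Normalize $u$ to have median zero. Let $\chi$ be a cutoff equal to one near $\Sigma$ and supported away from the handles. Apply \eqref{eq:almost} to the sets $\{1_E+\chi u>t\}$, $0<t<1$. The coarea formula gives
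$$
\Per(E)\le\int_N|D(1_E+\chi u)|+C\int_N|\chi u|\le\mathbf M(T)+C\int_{\widetilde N}|u|.
$$
Since $\|T\|=|Du|$ off $\Sigma$, it follows from \eqref{eq:poincare} that the weight $w=1+\kappa\delta$, for $\kappa$ large, satisfies
\begin{equation}\label{eq:exact}
\int w\,d\|T\|\ge\Per(E)+\int_{\widetilde N}|u|.
\end{equation}
Equality holds for $T=\llbracket\Sigma\rrbracket$. Also $T=0$ is excluded, so the class of $\Sigma$ is nonzero.

\emph{Step 3: perturbation.} Choose smooth $w_j\to w$ uniformly, with $|dw_j|$ bounded. By Theorem~\ref{thm:CMSW} there are metrics $g_j\to g$, converging smoothly, such that the $w_j^{2/p}g_j$-minimizers $T_j$ in the class of $\Sigma$ satisfy (iii). Multiplying $g_j$ by constants tending to one, we arrange that $g_j\ge g$. By \eqref{eq:exact}, the corresponding functions $u_j$ tend to zero in $L^1$.

Locally $T_j$ is the boundary of an integer-valued function, namely $1_E+u_j$ near $\Sigma$ and $u_j$ away from $\Sigma$. All superlevel sets of this function minimize perimeter, so they obey uniform volume density estimates. A superlevel set whose volume, or that of its complement, tends to zero in a ball is therefore trivial in the half ball for large $j$. Consequently $u_j$ vanishes outside a shrinking neighborhood of $\Sigma$, and $1_E+u_j=1_{E_j}$ for a set $E_j\subset N$. Transfer $g_j$ and $w_j$ to $N$ using $\chi$. Then (ii) holds, and (i) follows from the bound on $|dw_j|$.
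\end{proof}

\section{The descent framework}\label{sec:framework}
\subsection{The descent datum}
Fix $X$, $\Phi$, $Y$, $d$ and $\Omega$ as in Theorem~\ref{thm:fibre}. Call a compact subset of $X$ \emph{scattered} if each of its components lies in an open coordinate ball. Such sets are needed only for $d=11$.

\begin{lemma}\label{lem:scattered}
A scattered set has an open neighborhood with scattered closure, whose inclusion in $X$ is null-homotopic. The union of a scattered set and a compact $\HH^1$-null set is scattered.
\end{lemma}
\begin{proof}
In a compact Hausdorff space each component is the intersection of its clopen neighborhoods. A scattered set therefore splits into finitely many disjoint compact pieces, each inside a coordinate ball. Thicken these pieces disjointly, and use that $X$ is connected.

For the second assertion, suppose that a component of the union has more than one point and contains a point $x$ outside the scattered set. Then the $\HH^1$-null set meets every small sphere about $x$, which is impossible.
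\end{proof}

On an $m$-manifold, for functions $f,\rho$ and a map $\Psi$ to a Euclidean space, set
$$
\cS(g,f)=R_g+2\Delta f-\frac m{m+1}|df|^2,\qquad
\Pi_g(\rho,\Psi)=\frac12|\Psi|^2-2\sum_i|\rho\,d\Psi_i-\Psi_i\,d\rho|_g.
$$
Where $\rho>0$ we have $\Pi_g=\rho^2\sum_i(\frac12h_i^2-2|dh_i|)$ with $h_i=\Psi_i/\rho$. Thus $\{\rho=0\}$ acts as a shield, in the spirit of \cite{LUY24}. Note that $\Pi_g$ does not decrease when $g$ is enlarged, and that it vanishes for maps to $\R^0$.

\begin{definition}[The $m$-dimensional datum]\label{def:datum}
Let $\sigma>0$, $L=20/\sqrt\sigma$ and $d\le m\le n$. An $m$-dimensional datum is a tuple $(N,g,f,\rho,\Psi;U_0,U_1)$ with the following properties.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} $(N^m,g)$ is closed and oriented, and $f,\rho:N\to\R$ and $\Psi:N\to\R^{m-d}$ are smooth. A neighborhood of $K=\{\rho\ge0\}$ is embedded in $X$ as a normally framed submanifold.
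\item\label{D2} $U_0\subset U_1$ are open in $X$, and both are empty if $d\le10$. The closure of $U_1$ is scattered. Every path in $K$ from $U_0$ to $X\setminus U_1$ has $g$-length at least $L$.
\item\label{D3} On the compact set $K\setminus U_0$,
$$
\rho^2\bigl(\cS(g,f)-\sigma\bigr)+\Pi_g(\rho,\Psi)>0.
$$
\item\label{D4} Zero is a regular value of $\Psi$ on $\{\rho>0\}$. The fibre $Y_m=\{\Psi=0,\ \rho>0\}$ is framed cobordant to $Y$ if $d\le10$, and has the same class as $Y$ in $\Omega_d(X,U_1)$ if $d=11$.
\end{enumerate}
\end{definition}

By \ref{D3}, $\Psi$ has no zero on $\{\rho=0\}\setminus U_0$, so $Y_m\setminus U_0$ is compact. The relative class in \ref{D4} is that of any compact smooth domain in $Y_m$ containing $Y_m\setminus U_1$ in its interior. Its orientation or spin structure comes from $X$ and the framing.

\begin{lemma}\label{lem:initial}
For some $\sigma>0$ there is an $n$-dimensional datum.
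\end{lemma}
\begin{proof}
Take $g=g_X$, $f=0$, $U_0=U_1=\varnothing$ and $\Psi=\varepsilon\Phi$, with $\varepsilon$ so small that $R_g>2\sum|d\Psi_i|$. By \eqref{eq:Phi}, outside a compact set $K_0$ we have $|\Psi|\ge b>0$ and $2\sum|d\Psi_i|\le\frac18|\Psi|^2$. By completeness there is a smooth $\rho\le1$, equal to one near $K_0$, such that $\{\rho\ge0\}$ is compact and $2\sqrt k\,|d\rho|\le b/8$. Then $\rho^2R_g+\Pi_g(\rho,\Psi)>0$ on $\{\rho\ge0\}$, and \ref{D3} holds for small $\sigma$.

Let $N$ be the double of a compact smooth domain containing $\{\rho\ge0\}$ in its interior. Extend all the data smoothly, with $\rho<0$ on the second half.
\end{proof}

The constant $\sigma$ remains fixed from now on.

\subsection{Confinement and stability of the bubble}
For $\tau>0$, choose a smooth function $\eta_\tau$ on $\R$ with $0<\eta_\tau(t)\le\max\{t,\tau\}$, and $\eta_\tau(t)=t$ for $t\ge\tau$.

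\begin{lemma}\label{lem:confine}
Let $f,\rho,\beta\in C^\infty(N)$ and $h_\tau=\beta/\eta_\tau(\rho)$. If $\rho(x)\le0$ and $\beta(x)>0$, then a fixed neighborhood of $x$ lies in every $h_\tau$-bubble for all small $\tau$. If instead $\beta(x)<0$, a fixed neighborhood is disjoint from every such bubble.
\end{lemma}
\begin{proof}
For small $r$ there is an open geodesic ball $D$ of radius $r$ which contains $x$ and on which $\rho\le Cr^2$. If $d\rho(x)=0$, center it at $x$. Otherwise center it at distance $r-r^2$ from $x$ in the direction $-\nabla\rho$. Suppose $\beta(x)>0$. Then $h_\tau\ge c/r^2$ on $D$ for $\tau\le r^2$.

Let $\xi$ be the gradient of the squared distance from the center, divided by $2r$. It has length at most one on $D$ and is the outward normal on $\partial D$. Moreover $\operatorname{div}\xi-df(\xi)\le C/r<h_\tau$ on $D$ for small $r$. For a bubble $E$, the Gauss--Green formula gives
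$$
0\le\mathcal F(E\cup D)-\mathcal F(E)\le\int_{D\setminus E}\bigl(\operatorname{div}\xi-df(\xi)-h_\tau\bigr)e^{-f}.
$$
Hence $D\subset E$. The other case follows by passing to complements.
\end{proof}

\begin{proposition}\label{prop:bubble}
Fix a datum with $m>d$, and write $\Psi=(\Psi_1,\Psi')$ with $\Psi_1$ real-valued. There are $\tau>0$, a bubble $E$ with boundary $\Sigma$, a function $V\in C^\infty(N)$ and an open set $G=G_+\cup G_-\subset N$ such that, with $\rho'=\rho-\tau$:
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} $\overline{G_+}\subset E\cap\{\Psi_1>0\}$ and $\overline{G_-}\subset\{\Psi_1<0\}\setminus\overline E$. The map $\Psi'$ has no zero on $\{0\le\rho\le\tau\}\setminus(U_0\cup G)$.
\item\label{A2} $(\rho')^2V+\Pi_g(\rho',\Psi')>0$ on $\{\rho'\ge0\}\setminus(U_0\cup G)$.
\item\label{A3} $\lambda(\Sigma,R_\Sigma-\sigma-V)>0$.
\end{enumerate}
\end{proposition}
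\begin{proof}
Write $\cS=\cS(g,f)$ and $J=\rho^2(\cS-\sigma)+\Pi_g(\rho,\Psi_1)$. Then \ref{D3} reads $J+\Pi_g(\rho,\Psi')>0$. On the compact set $\{\rho=\Psi_1=0\}\setminus U_0$ we have $J=0$. Hence this set has an open neighborhood $O$ on which $J>-b$ and $\Pi_g(\rho,\Psi')>2b$, for some $b>0$. If $m=d+1$, the set is empty and we take $O=\varnothing$.

Let $E$ be a bubble for $h=\Psi_1/\eta_\tau(\rho)$. By Lemma~\ref{lem:confine}, the compact set $\{\rho=0\}\setminus(U_0\cup O)$ is covered by open sets $G_\pm$, independent of $\tau$, which satisfy the inclusions in \ref{A1} for all small $\tau$. On the compact set $K_1=K\setminus(U_0\cup O\cup G)$ the function $\rho$ is positive. Taking $\tau<\min_{K_1}\rho$ gives the rest of \ref{A1}.

Put $V_0=\cS-\sigma+\frac12h^2-2|dh|$. On $\{\rho'\ge0\}$ we have
$$
(\rho')^2V_0+\Pi_g(\rho',\Psi')\ge(\rho'/\rho)^2J+\Pi_g(\rho,\Psi')-C\tau.
$$
On $O$ the right side exceeds $b-C\tau$. On $K_1$ it converges uniformly to $J+\Pi_g(\rho,\Psi')$ as $\tau\to0$. Fix a small $\tau$. Then \ref{A2} holds for $V_0$, and hence for a smooth $V<V_0$ close to $V_0$.

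It remains to show that $\lambda(\Sigma,R_\Sigma-\sigma-V_0)\ge0$. The computation is that of \cite[Section 2.2]{BZ26}. Let $a=\frac m{m+1}$ and $f_\nu=df(\nu)$. By the Gauss equation, the second variation inequality for $\varphi\in C_c^\infty(\Sigma_\reg)$ is
\begin{multline*}
\int_\Sigma\Bigl(2|d\varphi|^2+\bigl(R_\Sigma+2\Delta_\Sigma f-a|d_\Sigma f|^2\bigr)\varphi^2\Bigr)e^{-f}\\
\ge\int_\Sigma\bigl(\cS+|A|^2+H^2-2Hf_\nu+af_\nu^2+2dh(\nu)\bigr)\varphi^2e^{-f}.
\end{multline*}
Since $|A|^2\ge H^2/p$ and $H=f_\nu+h$,
$$
|A|^2+H^2-2Hf_\nu+af_\nu^2\ge\frac2{m^2-1}\Bigl(f_\nu+\frac{m+1}2h\Bigr)^2+\frac12h^2.
$$
Set $\varphi=e^{f/2}\psi$. The right side of the second variation inequality is then at least $\int(\sigma+V_0)\psi^2$. After integration by parts, the left side equals
$$
\int_\Sigma\Bigl(2|d\psi|^2-2\psi\langle d\psi,df\rangle-\bigl(a-\tfrac12\bigr)\psi^2|d_\Sigma f|^2+R_\Sigma\psi^2\Bigr).
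$$
This is at most $Q_{R_\Sigma}(\psi)$, because $2+(a-\frac12)^{-1}=c_p$.
\end{proof}

\section{Step of the descent}\label{sec:step}
Fix a datum of dimension $m>d$, and let $p=m-1$. Apply Proposition~\ref{prop:approx} to the bubble of Proposition~\ref{prop:bubble}. For large $j$, conditions \ref{A1}--\ref{A3} hold for $E_j$ and $g_j$. Indeed, \ref{A1} follows from \ref{R2}, and \ref{A2} from $g_j\ge g$. Condition \ref{A3} follows from Lemma~\ref{lem:persist}, since $R_{\Sigma_j}\ge-|A|^2-C$ and Proposition~\ref{prop:curv} give \eqref{eq:formbound}.

Fix such a $j$, and write $E,\Sigma,S,g$ for $E_j,\Sigma_j,S_j,g_j$. We build the next datum from $\Sigma_\reg$.

\subsection{Preservation of the fibre class}
For $z\in\R^{p-d}$, put $\widehat\Psi=\Psi'-z$ and $S_0=S\cap K\cap\widehat\Psi^{-1}(0)$. If $d\le10$, then $\HH^{p-d}(S)=0$, so $S_0$ is empty for almost every $z$. If $d=11$, then $\HH^{p-d+1}(S)=0$, and the coarea inequality gives $\HH^1(S_0)=0$ for almost every $z$.

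Choose such a $z$ which is a regular value of $\Psi'$ both on $N$ and on $\Sigma_\reg$. Take it so small that \ref{A1} and \ref{A2} hold for $\Psi'-tz$, $0\le t\le1$. By Lemma~\ref{lem:scattered}, $\overline{U_1}\cup S_0$ has an open neighborhood $\widehat U_1$ with scattered closure. If $d\le10$, take $\widehat U_1=\varnothing$. Frame $\Sigma_\reg$ in $X$, near $K$, by the framing of $N$ followed by $-\nu$.

\begin{proposition}\label{prop:topology}
The fibre $\widehat Y=\Sigma_\reg\cap\{\widehat\Psi=0,\ \rho'>0\}$ is closed and framed cobordant to $Y$ if $d\le10$. It has the same class as $Y$ in $\Omega_d(X,\widehat U_1)$ if $d=11$.
\end{proposition}
\begin{proof}
Let $N^\circ=\{\rho>0\}\setminus S_0$. The submanifold $P=N^\circ\cap\widehat\Psi^{-1}(0)$ misses $S$ and is transverse to $\Sigma_\reg$. Choose $F\in C^\infty(N^\circ)$ whose restriction to $P$ is positive exactly on $P\cap E$ and has $P\cap\Sigma$ as regular zero set. On $N^\circ$, consider the successive linear homotopies
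$$
(\Psi_1,\Psi')\ \simeq\ (\Psi_1,\widehat\Psi)\ \simeq\ (F,\widehat\Psi).
$$
Neither has a zero in $G$, because $\Psi_1\ne0$ on $G$ and $F$ has the sign of $\Psi_1$ on $P\cap G$. By \ref{A1}, all their zeros outside $U_0$ lie in $\{\rho>\tau\}$. Since $S_0\subset\widehat U_1$, the part of the zero set lying over $X\setminus\widehat U_1$ is compact.

Make the homotopy transverse to zero, keeping its ends fixed. If $d\le10$, its zero set is a compact framed cobordism. If $d=11$, a sufficiently large compact domain in it is a bordism relative to $\widehat U_1$. The initial zero set is $Y_m\setminus S_0$, and the final one agrees with $\widehat Y$ outside $U_0$. Now apply \ref{D4}.
\end{proof}

\subsection{Construction of the next datum}
Write $\delta=\dist_g(\cdot,S)$. The following is a version of the cylindrical blow-up of Bi--Zhu \cite{BZ26}.

\begin{proposition}\label{prop:blowup}
There is a metric $\widehat g\ge g$ on $\Sigma_\reg$, satisfying $\widehat g\ge c\,\delta^{-2}g$ for some $c>0$ if $S\ne\varnothing$, with the following property. Near any compact subset of $\Sigma_\reg$ there is a smooth function $\widehat f$ such that $\cS(\widehat g,\widehat f)>\sigma+V$.
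\end{proposition}
\begin{proof}
It suffices to find $\widehat g$ for which $-c_p\Delta_{\widehat g}+R_{\widehat g}-\sigma-V$ has positive first Dirichlet eigenvalue on every compact connected smooth domain. Indeed, if $u>0$ is a first eigenfunction and $\widehat f=-\frac{c_p}2\log u$, then
$$
\cS(\widehat g,\widehat f)=R_{\widehat g}-c_p\frac{\Delta_{\widehat g}u}u>\sigma+V.
$$
If $S=\varnothing$, take $\widehat g=g$ and use \ref{A3}. Assume from now on that $S\ne\varnothing$, so that $p\ge11$.

Embed $(N,g)$ isometrically in a Euclidean space. Let $P_i$ be a maximal $r_i$-separated subset of $S$, where $r_i=2^{-i}$, and define
$$
\Gamma(x)=\sum_{i\ge0}r_i^{p-6}\sum_{y\in P_i}\bigl(|x-y|^2+r_i^2\bigr)^{-\frac{p-3}2}.
$$
By Theorem~\ref{thm:NV}, $\sum_ir_i^{p-6}\#P_i<\infty$, so $\Gamma$ is smooth off $S$. Summation over dyadic annuli about $x$ bounds the $i$-th term by $Cr_i\max\{r_i,\delta(x)\}^{-4}$. A term with $r_i$ comparable to $\delta(x)$ gives a lower bound. Hence
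$$
C^{-1}\delta^{-3}\le\Gamma\le C\delta^{-3}.
$$
The Euclidean mean curvature vector of $\Sigma_\reg$ is bounded. Therefore $q=|x-y|^2+r_i^2$ satisfies
$$
\Delta_\Sigma\,q^{-\frac{p-3}2}\le(p-3)\,q^{-\frac{p-1}2}\bigl(-1+C\sqrt q\bigr)\le C',
$$
and so $\Delta_\Sigma\Gamma\le C$.

Put $w=1+\varepsilon\Gamma$, $\widehat g=w^{2/3}g$ and $v=w^{(p-2)/6}$. The conformal transformation law gives, for $\psi\in C_c^\infty(\Sigma_\reg)$ and $\phi=\psi/v$,
$$
\int\Bigl(c_p|d\phi|_{\widehat g}^2+(R_{\widehat g}-\sigma-V)\phi^2\Bigr)\,d\HH^p_{\widehat g}=Q_{W_\varepsilon}(\psi),
$$
where
$$
W_\varepsilon=R_\Sigma-\frac8{p(p-2)}\frac{\Delta_\Sigma v}v-w^{2/3}(\sigma+V).
$$
Here we used $\frac{4(p-1)}{p-2}-c_p=\frac8{p(p-2)}$. For small $\varepsilon$ we have $\Delta_\Sigma w\le w$, and consequently
$$
-W_\varepsilon\le|A|^2+\tfrac29|d\log w|^2+C\varepsilon^{2/3}\delta^{-2}+C.
$$
Testing $\Delta_\Sigma w\le w$ against $\psi^2/w$ gives
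$$
\int|d\log w|^2\psi^2\le4\int|d\psi|^2+2\int\psi^2.
$$
Together with Proposition~\ref{prop:curv}, this yields \eqref{eq:formbound} for $W_\varepsilon$, since $2+\frac89+C\varepsilon^{2/3}\le3$. As $\varepsilon\to0$, $W_\varepsilon$ converges locally uniformly to $R_\Sigma-\sigma-V$. Lemma~\ref{lem:persist}(ii), with $\Sigma_j=\Sigma$, and \ref{A3} show that $\lambda(\Sigma,W_\varepsilon)>0$ for small $\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:next}
There is a datum of dimension $m-1$.
\end{proposition}
\begin{proof}
If $S_0=\varnothing$, put $\widehat U_0=U_0$. Otherwise $\widehat g\ge c\dist(\cdot,S_0)^{-2}g$, so $\log\dist(\cdot,S_0)$ is Lipschitz for $\widehat g$. Hence $S_0$ has an open neighborhood in $\widehat U_1$ from which every path in $\Sigma_\reg\cap K$ to $X\setminus\widehat U_1$ has $\widehat g$-length at least $L$. Let $\widehat U_0$ be the union of this neighborhood with $U_0$. Since the metric has only increased, \ref{D2} holds for $\widehat U_0$ and $\widehat U_1$.

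The map $\widehat\Psi$ has no zero on the compact set $S\cap\{\rho'\ge0\}\setminus\widehat U_0$. By this fact and \ref{A2}, there are $b>0$ and a neighborhood $O$ of $S$ in $\Sigma$ such that
\begin{equation}\label{eq:nearS}
\tfrac12|\widehat\Psi|^2\ge b\quad\text{and}\quad(\rho')^2V+\tfrac12|\widehat\Psi|^2\ge b\qquad\text{on }O\cap\{\rho'\ge0\}\setminus\widehat U_0.
\end{equation}
Let $\zeta:\Sigma_\reg\to[0,1]$ be a smoothing of a slowly varying function of $\log\delta$. We can arrange that $\zeta=1$ near $S$, that $\zeta$ is supported in an arbitrarily small neighborhood of $S$ inside $O$, and that $|d\zeta|_{\widehat g}$ is arbitrarily small. If $S=\varnothing$, take $\zeta=0$. Define
$$
\widehat\rho=\rho'-\bigl(1+\max|\rho'|\bigr)\zeta.
$$
Then $\widehat K=\{\widehat\rho\ge0\}$ is a compact subset of $\Sigma_\reg\cap\{\rho'\ge0\}$. We claim that
\begin{equation}\label{eq:nextD3}
\widehat\rho^{\,2}V+\Pi_{\widehat g}(\widehat\rho,\widehat\Psi)>0\quad\text{on }\widehat K\setminus\widehat U_0.
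\end{equation}
Off $\spt\zeta$ this follows from \ref{A2}, because $\Sigma\cap G=\varnothing$ and $\widehat g\ge g$. On $\spt\zeta$ we have $0\le\widehat\rho\le\rho'$, so \eqref{eq:nearS} gives $\widehat\rho^{\,2}V+\frac12|\widehat\Psi|^2\ge b$. The remaining terms of $\Pi_{\widehat g}$ are bounded by $C(\delta+|d\zeta|_{\widehat g})$, which we may take to be less than $b$. This proves \eqref{eq:nextD3}.

Choose a compact smooth domain in $\Sigma_\reg$ containing $\widehat K$ in its interior, and take $\widehat f$ on it from Proposition~\ref{prop:blowup}. Let $\widehat N$ be its double. Extend $\widehat g,\widehat f,\widehat\rho,\widehat\Psi$ smoothly, with $\widehat\rho<0$ on the second half. Then \ref{D1} holds, and \ref{D3} follows from \eqref{eq:nextD3}. By \eqref{eq:nearS}, the new fibre agrees with $\widehat Y$ outside $\widehat U_0$. Proposition~\ref{prop:topology} gives \ref{D4}.
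\end{proof}

\subsection{The terminal datum}
In dimension $m=d$, condition \ref{D3} says that $\rho>0$ and $\cS(g,f)>\sigma$ on $K\setminus U_0$. Moreover $Y_d=\{\rho>0\}$.

\begin{proposition}\label{prop:cut}
Let $m=d=11$. There is a compact smooth domain $Y'\subset Y_d$, containing $K\setminus U_1$ in its interior, whose double admits a PSC metric.
\end{proposition}
\begin{proof}
Let $O$ be the open $L$-neighborhood of $K\setminus U_1$ in $N$. A path can leave $K$ only through $\{\rho=0\}\subset U_0$. Hence \ref{D2} gives $O\subset Y_d\setminus U_0$, and $\cS=\cS(g,f)>\sigma$ on $O$.

Choose a smooth $\vartheta:N\to[-2,2]$ which equals $2$ on $K\setminus U_1$ and $-2$ outside $O$, with $|d\vartheta|\le5/L=\sqrt\sigma/4$. Let $E$ be a bubble for $h=\sqrt\sigma\sin\vartheta/\eta_\tau(\cos\vartheta)$. By Lemma~\ref{lem:confine}, for small $\tau$ we have $K\setminus U_1\subset E\Subset O$, and $h=\sqrt\sigma\tan\vartheta$ on $E\cap\{h<0\}$. Thus $h_-=\max\{-h,0\}$ satisfies
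\begin{equation}\label{eq:hminus}
\cS+\tfrac12h_-^2-2|dh_-|\ge\tfrac\sigma2\quad\text{a.e. on }E.
\end{equation}

\emph{Step 1: the conformal form of $E$ is positive.} Write $\Sigma=\partial E$ and
$$
\cE(\psi)=\int_E\Bigl(\frac{4(d-1)}{d-2}|d\psi|^2+R_g\psi^2\Bigr)+2\int_\Sigma H\psi^2.
$$
For Lipschitz $v\ge0$, compare $E$ with $E\setminus\{v>t\}$ and integrate over $t>0$. This gives
\begin{equation}\label{eq:trace}
\int_\Sigma ve^{-f}\le\int_E\bigl(|dv|+hv\bigr)e^{-f}.
\end{equation}
Let $\psi$ be Lipschitz and put $\omega=2d\psi+\psi\,df$. Taking $v=h_-\psi^2e^f$, we obtain
$$
\int_\Sigma h_-\psi^2\le\int_E\bigl(|dh_-|\psi^2+h_-|\psi||\omega|-h_-^2\psi^2\bigr).
$$
Now use $H\ge df(\nu)-h_-$, and apply the divergence theorem to $\psi^2\nabla f$:
$$
\cE(\psi)\ge\int_E\Bigl(|\omega|^2+\frac{|2d\psi|^2}{d-2}-\frac{|\psi\,df|^2}{d+1}-2h_-|\psi||\omega|+\bigl(\cS+2h_-^2-2|dh_-|\bigr)\psi^2\Bigr).
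$$
By the Cauchy--Schwarz inequality,
$$
\frac{|\psi\,df|^2}{d+1}\le\frac{|\omega|^2}3+\frac{|2d\psi|^2}{d-2},\qquad
2h_-|\psi||\omega|\le\frac23|\omega|^2+\frac32h_-^2\psi^2.
$$
Together with \eqref{eq:hminus}, this proves
\begin{equation}\label{eq:escobar}
\cE(\psi)\ge\frac\sigma2\int_E\psi^2.
\end{equation}
The singular set has zero capacity, so Lipschitz functions are dense in $H^1(E)$. By \eqref{eq:trace}, $\cE$ is continuous in the $H^1$ norm. Hence \eqref{eq:escobar} holds on $H^1(E)$.

\emph{Step 2: passage to a smooth domain.} Take $E_j,g_j$ from Proposition~\ref{prop:approx}. Here $p=10$, so the $E_j$ are smooth, and $K\setminus U_1\subset E_j\Subset O$ for large $j$. Let $\cE_j$ be their conformal forms. We claim that $\cE_j$ is positive definite for large $j$. Suppose instead that $\cE_j(\psi_j)\le0$ and $\int_{E_j}\psi_j^2=1$ along a subsequence.

By Proposition~\ref{prop:approx}(ii), the comparison used for \eqref{eq:trace} applies to $E_j$ in small balls. A partition of unity gives $\int_{\Sigma_j}v\le C\int_{E_j}(|dv|+v)$, uniformly in $j$. Since $|H|\le\Lambda$, the choice $v=\psi_j^2$ bounds $\psi_j$ in $H^1(E_j)$. Next take $v=|\psi_j|^{2(d-1)/(d-2)}$, and apply the Sobolev inequality of $N$ to $v1_{E_j}$. This bounds $\psi_j$ in $L^{2d/(d-2)}(E_j)$ and in $L^{2(d-1)/(d-2)}(\Sigma_j)$. Thus neither the interior nor the boundary $L^2$ mass concentrates at $S$.

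Away from $S$ the domains converge in $C^1$, and their mean curvatures converge weakly. A subsequence of $\psi_j$ therefore has a limit $\psi\in H^1(E)$ with $\int_E\psi^2=1$ and $\cE(\psi)\le0$. This contradicts \eqref{eq:escobar}.

Set $Y'=\overline{E_j}$ for large $j$. The form $\cE_j$ stays positive when $H$ is replaced by $H-\varepsilon$, for small $\varepsilon>0$. On each component, a positive first eigenfunction $u$ of this form gives a metric $u^{4/(d-2)}g_j$ with positive scalar curvature and strictly mean convex boundary. The double of such a manifold admits a PSC metric by \cite[Theorem 5.7]{GL80a}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibre}]
By Lemma~\ref{lem:initial} and Proposition~\ref{prop:next}, there is a datum of dimension $d$.

If $d\le10$, then $Y_d=K$ is a closed manifold, framed cobordant to $Y$. On it the metric $e^{-2f/(d-1)}g$ has scalar curvature
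$$
e^{\frac{2f}{d-1}}\Bigl(R_g+2\Delta f-\frac{d-2}{d-1}|df|^2\Bigr)\ge e^{\frac{2f}{d-1}}\cS(g,f)>0.
$$
This proves (i), and also (ii) for $d\le10$.

Let $d=11$, and take $Y'$ from Proposition~\ref{prop:cut}. Then $[Y']=[Y]$ in $\Omega_{11}(X,U_1)$. Identify this group with the kernel of $\Omega_{11}(X\cup CU_1)\to\Omega_{11}(\mathrm{pt})$, where $CU_1$ is the cone on $U_1$. The class $[Y']$ corresponds to the double $DY'$, mapped by the inclusion on its first half and into the cone on its second half. The class $[Y]$ corresponds to $[Y]-[Y\to\mathrm{pt}]$. By Lemma~\ref{lem:scattered}, the inclusion of $U_1$ is null-homotopic, so $X\cup CU_1$ retracts onto $X$. Applying the retraction, we obtain
$$
[Y]=[DY'\to X]+[Y\to\mathrm{pt}]\quad\text{in }\Omega_{11}(X).
$$
The first summand has a PSC representative. So does the second, because $\Omega_{11}^{\mathrm{Spin}}(\mathrm{pt})=0$ \cite{ABP67} and every class in $\Omega_{11}^{\mathrm{SO}}(\mathrm{pt})$ contains a PSC manifold \cite{GL80b}.
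\end{proof}

\appendix
\section{Torus stability and new obstructions}\label{app:stability}
By \cite{GL80b,GL83} and Perelman's geometrization theorem, a closed connected oriented three-manifold admits a PSC metric exactly when it has no aspherical prime summand. Its fundamental group is then a free product of finite groups and copies of $\Z$. A map from it to an aspherical manifold $Q$ kills the finite factors, and so factors through a graph up to homotopy. Hence
\begin{equation}\label{eq:H3}
H_3^+(Q)=0\quad\text{for every aspherical manifold }Q.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Let $Z^k$ be closed, connected and nonpositively curved. If $Y$ admits a PSC metric, shrinking it gives one on $Y\times Z$. Conversely, lift a PSC metric on $Y\times Z$ to $X=Y\times\widetilde Z$. The inverse of an exponential map of $\widetilde Z$ defines a smooth proper Lipschitz map $\Phi:X\to\R^k$ with fibre $Y$. Thus Theorem~\ref{thm:fibre} applies.

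If $d=2$ or $3$, it gives $[Y]\in H_d^+(Y)$. Then $Y$ is a sphere when $d=2$, and has no aspherical summand when $d=3$, by \eqref{eq:H3}.

For $d\ge5$ we use the bordism form of the surgery theorem \cite{GL80b,SY79}; see \cite{EF21}. Suppose that the stable tangent bundle of $Y$ is classified through a $2$-connected map $Y\to\mathcal B$ over $BO$. If $Y$ is $\mathcal B$-bordant to a PSC manifold, then $Y$ admits a PSC metric. For $d\le10$, apply this with $\mathcal B=Y$ and Theorem~\ref{thm:fibre}(i): the stable tangent bundle of a framed cobordism in $X\times[0,1]$ is pulled back from $Y$. For $d=11$, apply it with $\mathcal B=B\mathrm{Spin}\times B\pi_1(Y)$ or $\mathcal B=B\mathrm{SO}\times B\pi_1(Y)$, respectively, and Theorem~\ref{thm:fibre}(ii).
\end{proof}

\begin{proposition}\label{prop:example}
For every $n\ge5$ there is a closed oriented $M^n$ which is not SYS, is rationally inessential and has non-spin universal cover, and such that no connected sum $M\#Z$ admits a complete PSC metric.
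\end{proposition}
\begin{proof}
Let $Q_0$ be the flat Hantzsche--Wendt three-manifold, for which $H_1(Q_0;\Z)=(\Z/4)^2$, and put $Q=Q_0\times Q_0$. By the K\"unneth formula, $H_3(Q;\Z)$ contains a nonzero torsion class $z$. Represent $z$ by a closed oriented three-manifold, and multiply by $\T^{n-3}$. By surgery, make the resulting map to $Q\times\T^{n-3}$ an isomorphism on fundamental groups. Let $M$ be the connected sum of the result with a closed simply connected non-spin manifold.

The fundamental class of $M$ maps to the torsion class $z\times[\T^{n-3}]$, so $M$ is rationally inessential. All integral one-classes of $M$ come from $\T^{n-3}$. Any product of $n-2$ of them therefore vanishes, and $M$ is not SYS. Capping $[M]$ with the $n-3$ torus classes gives a class which maps to $\pm z$ in $H_3(Q;\Z)$. By \eqref{eq:H3} this class does not lie in $H_3^+(M)$. The assertion follows from Theorem~\ref{thm:main}.
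\end{proof}

\end{document}
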